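\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\lk}{\operatorname{lk}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\muCZ}{\mu_{\mathrm{CZ}}}
\newcommand{\ECH}{\operatorname{ECH}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\fF}{{\mathcal F}}
\newcommand{\kK}{{\mathcal K}}
\newcommand{\p}{\partial}
\numberwithin{equation}{section}

\title[Knots on Convex Hypersurfaces]{Knotted Closed Characteristics on Convex Hypersurfaces in $\RR^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

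\begin{document}

\begin{abstract}
We show that a periodic orbit of genus $g\ge 2$ of a dynamically convex Reeb flow on the $3$--sphere is a closed braid with at most $g$ strands around some unknotted orbit. If the linearized flow rotates at a positive rate, this braid becomes positive after adding one full twist. It follows that only finitely many knots of each genus occur as closed characteristics of strictly convex hypersurfaces in $\RR^4$. Up to genus three, they are exactly the knots that occur on ellipsoids.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Definitions and main result}

Hofer, Wysocki and Zehnder proved in \cite{HWZ98} that every strictly convex hypersurface in $\RR^4$ carries an unknotted closed characteristic bounding a global surface of section. It is an open problem to determine which other knots can be closed characteristics of such a hypersurface. The strongest restriction known, due to Hryniewicz and Salom\~ao \cite{HS}, leaves infinitely many candidates in every genus $g\ge 2$. We prove here that the answer is a finite list in each genus, and we solve the problem for $g\le 3$.

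Throughout, a \emph{strictly convex hypersurface} is the smooth boundary of a compact convex domain, with positive definite second fundamental form. It carries the boundary orientation. We write $T(p,q)$ for the positive torus knot.

\begin{thm}
\label{thm:main}
Let $\kK_g$ be the set of knot types of Seifert genus $g$ that occur as a closed characteristic of some strictly convex hypersurface in $\RR^4$. Then $\kK_g$ is finite, and for $g\ge2$ its members have crossing number at most $2g^2+g-1$. Moreover,
$$
\kK_1=\{T(2,3)\},\qquad \kK_2=\{T(2,5)\},\qquad \kK_3=\{T(2,7),\,T(3,4)\}.
$$
\end{thm}

Convexity enters only through two properties of the linearized flow, which we now recall in order to state the results in their natural generality.

Let $\xi=\ker\lambda_0$ be the standard contact structure on $S^3\subset\CC^2$. By a \emph{contact form} on $S^3$ we always mean $\lambda=f\lambda_0$ with $f>0$. The characteristics of a hypersurface that is star-shaped about the origin are the Reeb trajectories of such a form. Fix a global symplectic frame of $\xi$. For a nonzero vector $v\in\xi$, let $\Theta(t,v)$ be the change in the argument of $v$, measured in this frame, under the linearized Reeb flow during the time interval $[0,t]$. A periodic orbit $P$ of period $T$, not necessarily minimal, has \emph{rotation number}
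$$
\rho(P)=\lim_{k\to\infty}\frac{\Theta(kT,v)}{2\pi k},
$$
where $v$ is any nonzero vector of $\xi$ along $P$. If $P$ is nondegenerate, its Conley-Zehnder index is $\muCZ(P)=\lfloor\rho(P)\rfloor+\lceil\rho(P)\rceil$. If $P$ is simply covered, its \emph{self-linking number} $\slk(P)$ is the linking number of $P$ with its push-off along the frame.

\begin{defn}
The form $\lambda$ is \emph{dynamically convex} if $\rho(P)>1$ for every periodic orbit $P$. Equivalently, the lower semicontinuous extension of $\muCZ$ is at least $3$ on every periodic orbit. We say that $\lambda$ has \emph{positive rotation} if there are constants $a>0$ and $b\ge0$ such that
\begin{equation}
\label{eqn:rotation}
\Theta(t,v)\ge at-b\qquad\text{for all $t\ge0$ and all nonzero $v\in\xi$.}
\end{equation}
\end{defn}

Strictly convex hypersurfaces have both properties; see \cite[Theorem~3.4]{HWZ98} and \cite[\S8]{HS}. An unknotted simple orbit with self-linking number $-1$ is called a \emph{Hopf orbit}. The restriction mentioned above is contained in the following result, which we shall use.

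\begin{thm}[{\cite[Theorems~1.2 and~1.3]{HS}}]
\label{thm:HS}
Every simple periodic orbit $P$ of a dynamically convex contact form on $S^3$ is a fibered knot with $\slk(P)=2g(P)-1$. It binds an open book whose pages are $\p$--strong positive global surfaces of section.
\end{thm}

The meaning of the last sentence is recalled in \S\ref{subsec:frames}. For a Hopf orbit $\gamma$ the pages are disks, so every other simple orbit $K$ is a closed braid with axis $\gamma$ and $\lk(K,\gamma)$ strands. This number depends on $\gamma$, and our first step is to show that $\gamma$ can be chosen well.

\begin{thm}
\label{thm:linking}
Let $K$ be a simple periodic orbit of genus $g\ge1$ of a dynamically convex contact form on $S^3$. Then there is a Hopf orbit $\gamma$ with
$$
\lk(K,\gamma)\le\max\{2,g\}.
$$
In particular, the braid index of $K$ is at most $\max\{2,g\}$.
\end{thm}

\begin{cor}
\label{cor:lowGenus}
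The nontrivial knots of genus at most three that occur as periodic orbits of dynamically convex contact forms on $S^3$ are exactly $T(2,3)$, $T(2,5)$, $T(2,7)$ and $T(3,4)$.
\end{cor}

The second step controls the braid itself. Let $\sigma_1,\ldots,\sigma_{n-1}$ be the standard generators of the braid group $B_n$, given by counterclockwise half twists, and let $\Delta^2=(\sigma_1\cdots\sigma_{n-1})^n$ be the full twist.

\begin{thm}
\label{thm:positive}
Suppose $\lambda$ is dynamically convex and has positive rotation. Let $\gamma$ be a Hopf orbit, let $K\ne\gamma$ be a simple periodic orbit of genus $g$, and set $n=\lk(K,\gamma)$. Then $K$ is the closure of $\beta_+\Delta^{-2}$, where $\beta_+$ is a positive word of length $n^2+2g-1$ in $\sigma_1,\ldots,\sigma_{n-1}$. In particular, the knot type of $K$ has a Legendrian representative with Thurston-Bennequin number $2g-1$.
\end{thm}

None of these statements assumes nondegeneracy.

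\subsection{Outline of the proof}

Theorem~\ref{thm:linking} is modeled on the classical construction of adjoint curves. If $C$ is a nodal plane curve of degree $m$ and geometric genus $g$, then the curves of degree $m-3$ through its nodes meet $C$ in only $2g-2$ further points, however large $m$ is. In \S\ref{sec:hopf} we join $K$ to a very large torus knot by an immersed symplectic cylinder with positive double points. The torus knot is a Reeb orbit of an ellipsoid, whose embedded contact homology is known. The cobordism maps reviewed in \S\ref{sec:ECH} then supply a broken holomorphic curve that starts on the ellipsoid, has an end at each double point, and also ends on an orbit of index $3$ of the given flow. Its intersections with the cylinder are positive, and the double points use up all but at most $\max\{2,g\}$ of them. What remains bounds the linking number of the index~$3$ orbit with $K$.

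Theorem~\ref{thm:positive} is proved in \S\ref{sec:braids} by elementary means. From \eqref{eqn:rotation} we construct a vector field on the pages which the linearized flow always crosses counterclockwise. Straightening this vector field turns the flow into a twist flow, and the orbits of a twist flow can cross in only one way. The extra full twist accounts for the difference between the frame of the pages and the global frame of $\xi$.

\subsection{Discussion}

Without a convexity assumption there are no restrictions: Etnyre and Ghrist \cite{EtnyreGhrist} found a single Reeb flow on the tight $3$--sphere whose orbits realize all knots. Orbits of small index or minimal action on convex hypersurfaces were studied in \cite{HainzHamenstaedt,AEK}. Hryniewicz, Salom\~ao and Siefring \cite{HSS} showed that a symplectically slice orbit of a dynamically convex flow is a Hopf orbit, which excludes certain transverse knots. Theorem~\ref{thm:HS} goes much further, and already determines $\kK_1$. In every genus $g\ge2$, however, there are infinitely many fibered knots having a transverse representative with $\slk=2g-1$, for instance those of Misev \cite{Misev}. Theorem~\ref{thm:main} rules out all but finitely many of them.

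Our finiteness argument applies to every dynamically convex form with positive rotation. By \cite[\S1 and \S8]{HS} and the references there, this includes the lifts to $S^3$ of the geodesic flows of strictly $1/4$--pinched $2$--spheres, and of the bounded components of the regularized planar circular restricted three-body problem below the first critical energy.

Theorem~\ref{thm:main} has a counterpart for L-space knots. There, finiteness in each genus was conjectured by Hedden and Watson \cite{HeddenWatson}, and $T(2,5)$ is known to be the only example of genus two \cite{FRW}. We do not use any relation between the two problems.

Several of our tools are borrowed. The filtration of embedded contact homology by linking with an orbit is due to Hutchings \cite{Hutchings:mean}, and was applied to torus knots by Nelson and Weiler \cite{NelsonWeiler}. The cylinder in \S\ref{subsec:cylinder} is an instance of the constructions of Etnyre and Golla \cite{EtnyreGolla}. The detection of Hopf orbits by the $U$--map appears in \cite{HHR}. The positivity of braids in twist systems is classical, see \cite{GVV}, and the straightening in \S\ref{subsec:twist} is Smale's \cite{Smale}.

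We do not determine $\kK_g$ for $g\ge4$. Nor do we know whether the assumption of positive rotation can be dropped from Theorem~\ref{thm:positive}.

\section{Holomorphic curves and linking numbers}
\label{sec:ECH}

\subsection{Embedded contact homology}
\label{subsec:facts}

We list the properties of embedded contact homology that are needed, and refer to \cite{Hutchings:notes} for the definitions. Coefficients are in $\ZZ/2$.

Let $Y$ be a closed $3$--manifold with a nondegenerate contact form, and choose a generic admissible almost complex structure on $\RR\times Y$. An \emph{orbit set} is a finite set of simple Reeb orbits with positive multiplicities. Its \emph{action} is the sum of the periods, counted with multiplicity. The group $\ECH^L(Y)$ is the homology of a complex generated by certain orbit sets of action less than $L$, and the empty set is a cycle. The differential $\p$ counts holomorphic currents of ECH index $1$. Each component of $Y$ gives a chain map $U$, which counts currents of ECH index $2$ through a generic point over that component. For disconnected $Y$ the complex is the part of action less than $L$ in the tensor product of the complexes of the components.

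\begin{enumerate}
\item[(E1)] A current of ECH index $i\in\{1,2\}$ consists of trivial cylinders and one embedded curve of Fredholm index $i$ \cite[Proposition~3.7]{Hutchings:notes}.

\item[(E2)] On $(S^3,\xi)$, a connected curve of genus $g$ with positive ends at $P_1,\ldots,P_r$ and no negative ends has Fredholm index
$$
2g-2+r+\sum_{i=1}^r\muCZ(P_i).
$$
A current from a single simple orbit $P$ to $\emptyset$ has ECH index $\slk(P)+\muCZ(P)$. These are the index formulas of \cite[\S3]{Hutchings:notes} in the global frame.

\item[(E3)] For connected $Y$, let $c_k$ be the infimum of those $L$ for which some $x\in\ECH^L(Y)$ satisfies $U^kx=[\emptyset]$. This number scales linearly with the contact form $f\lambda_0$, and extends to degenerate forms as a $C^0$--continuous function of $f$. For the boundary of the ellipsoid
$$
E(a,b)=\left\{\pi|z_1|^2/a+\pi|z_2|^2/b\le1\right\},
$$
the sequence $c_0,c_1,\ldots$ lists the numbers $ia+jb$, with integers $i,j\ge0$, in increasing order with repetitions \cite{Hutchings:quantitative}.

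\item[(E4)] A connected exact symplectic cobordism $W$ with nondegenerate positive and negative boundaries $Y_\pm$ induces a map $\Phi:\ECH^L(Y_+)\to\ECH^L(Y_-)$. It satisfies $\Phi[\emptyset]=[\emptyset]$ and $\Phi U_+=U_-\Phi$, where $U_\pm$ is the $U$--map of any component of $Y_\pm$ \cite[Theorem~2.3]{Hutchings:quantitative}.

\item[(E5)] Let $J$ be any compatible almost complex structure on the completion $\widehat W$ that agrees on the ends with those used to define the two complexes. Then $\Phi$ is induced by a chain map $\widehat\Phi$ such that $\langle\widehat\Phi\alpha_+,\alpha_-\rangle\ne0$ only if there is a broken $J$--holomorphic curve from $\alpha_+$ to $\alpha_-$ \cite[Theorem~1.9]{HutchingsTaubes}.
\end{enumerate}

A broken curve has one level in $\widehat W$ and possibly further levels in $\RR\times Y_\pm$. The action does not increase as one passes down through the levels. It will be important that $J$ in (E5) need not be generic on $W$.

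\subsection{A linking inequality}

Suppose now that $W$ is diffeomorphic to a $4$--ball with finitely many open balls removed, $Y_+$ being the outer boundary. Let $Z\subset\widehat W$ be a properly embedded $J$--holomorphic surface which coincides on the ends with the cylinders over links $B_\pm\subset Y_\pm$ of simple Reeb orbits.

For a simple orbit $P$ in one of the boundary spheres, let $\theta(P)$ be its rotation number with respect to its Seifert framing. If $B$ is the part of $B_\pm$ in the same sphere, set
$$
\fF(P)=\begin{cases}
\lk(P,B)&\text{if $P\not\subset B$,}\\
\lk(P,B\setminus P)+\theta(P)&\text{if $P\subset B$.}
\end{cases}
$$
Extend $\fF$ additively to orbit sets. The following is a version of an argument from \cite{Hutchings:mean}.

\begin{lemma}
\label{lemma:filtration}
Suppose there is a broken $J$--holomorphic curve from $\alpha_+$ to $\alpha_-$ whose level in $\widehat W$ has no component covering a component of $Z$. Then $\fF(\alpha_-)\le\fF(\alpha_+)$.
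\end{lemma}

\begin{proof}
By additivity it suffices to treat one connected somewhere injective curve $u$ in one level. In the levels $\RR\times Y_\pm$ we let $Z$ stand for $\RR\times B_\pm$. Trivial cylinders in these levels give equality, so we may assume that $u$ is not a component of $Z$.

By the asymptotic formula \cite{HWZ96} and unique continuation, $u$ is disjoint from $Z$ far out on the ends. Truncate it there, and let $\zeta_\pm\subset Y_\pm\setminus B_\pm$ be the resulting boundary loops. Capping off both surfaces inside the balls that were removed, we find that their intersection number is
$$
\lk(\zeta_+,B_+)-\lk(\zeta_-,B_-),
$$
where the second term is summed over the components of $Y_-$. This number is nonnegative by positivity of intersections.

An end at the $m$--fold cover of an orbit $P\not\subset B_\pm$ contributes exactly $m\fF(P)$ to $\lk(\zeta_\pm,B_\pm)$. Suppose $P\subset B_\pm$. By the winding bounds of \cite{HWZ95}, a positive end winds at most $\lfloor m\theta(P)\rfloor$ times around $P$ in the Seifert framing, and a negative end at least $\lceil m\theta(P)\rceil$ times. The contribution is therefore at most $m\fF(P)$ at a positive end and at least $m\fF(P)$ at a negative end. The inequality follows.
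\end{proof}

\section{Hopf orbits with small linking number}
\label{sec:hopf}

\subsection{The setup}

This section proves Theorem~\ref{thm:linking}. Fix a dynamically convex form $\lambda$ and a simple orbit $K$ of genus $g\ge1$, so that $\slk(K)=2g-1\ge 1$.

We use twice the standard fact that, given a contact form and finitely many of its simple orbits, one can make the form nondegenerate by multiplying it by a function $f$ that is $C^\infty$--close to $1$ and satisfies $f=1$ and $df=0$ along these orbits. (First choose the Hessian of $f$ along the orbits so that all their iterates are nondegenerate, then perturb generically in their complement.) The given orbits and their periods are unchanged. In particular, we can choose nondegenerate forms $\lambda_j\to\lambda$, each having $K$ as an orbit.

\begin{lemma}
\label{lemma:plane}
Given $L>0$, the following hold for all large $j$. Let $\alpha$ be a generator for $\lambda_j$ of action less than $L$.
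\begin{enumerate}
\item[(i)] $\langle\p\alpha,\emptyset\rangle=0$.
\item[(ii)] If $\langle U\alpha,\emptyset\rangle\ne0$, then $\alpha$ is a single simple orbit with $\muCZ(\alpha)=3$ and $\slk(\alpha)=-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Arzel\`a-Ascoli theorem and the continuity of rotation numbers, all orbits of $\lambda_j$ of period at most $L$ have $\rho>1$ once $j$ is large. The $m$--fold cover of such an orbit has $\muCZ\ge2m+1$. By (E2), a connected curve of genus $g'$ with $r$ positive ends at such orbits and no negative ends has index at least $2g'-2+4r$. It thus has index at least $2$, with equality only for a plane asymptotic to a simple orbit of index $3$. A current from $\alpha$ to $\emptyset$ contains no trivial cylinders, so both claims follow from (E1) and (E2).
\end{proof}

\subsection{A nodal cylinder}
\label{subsec:cylinder}

For coprime integers $p,q\ge2$, let $\lambda_{p,q}$ be the contact form on $S^3$ induced by $\p E(p,q)$. Its Reeb flow is
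$$
(z_1,z_2)\mapsto\big(e^{2\pi it/p}z_1,\ e^{2\pi it/q}z_2\big).
$$
The \emph{axes} $P_1=\{z_2=0\}$ and $P_2=\{z_1=0\}$ are orbits of periods $p$ and $q$. Every other orbit $T$ is a torus knot of type $T(p,q)$ and period $pq$, and
\begin{equation}
\label{eqn:axes}
\lk(P_1,T)=p,\qquad\lk(P_2,T)=q.
\end{equation}
Denote its genus by $d=(p-1)(q-1)/2$.

We give $\RR\times S^3$ the Liouville form $e^a\lambda_0$, where $a$ is the first coordinate. A contact form $f\lambda_0$ is then induced on the hypersurface $\{a=\log f\}$, which we call its \emph{graph}.

\begin{lemma}
\label{lemma:cylinder}
There are coprime $p,q\ge2$, an orbit $T$ of $\lambda_{p,q}$ as above, and a properly immersed symplectic cylinder $Z_0\subset\RR\times S^3$ such that
\begin{enumerate}
\item[(i)] $Z_0$ coincides with $\RR\times K$ for $a\ll0$ and with $\RR\times T$ for $a\gg0$;
\item[(ii)] $Z_0$ is embedded except for $\nu:=d-g$ double points;
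\item[(iii)] each double point is the origin of a Darboux chart in which the two branches are the complex coordinate axes.
\end{enumerate}
\end{lemma}

\begin{proof}
A closed braid with strands $\zeta_k(t)\in\CC$ determines the curve
$$
\Big(\epsilon\zeta_k(t),\ \sqrt{1-\epsilon^2|\zeta_k(t)|^2}\,e^{2\pi it}\Big)\in S^3,
$$
which is positively transverse to $\xi$ for small $\epsilon$, uniformly in compact families. By Bennequin \cite{Bennequin}, $K$ is transversely isotopic to the curve obtained in this way from some $\beta\in B_p$, and $\slk(K)=e(\beta)-p$, where $e$ is the exponent sum. We have $p\ge2$ since $\slk(K)\ge1$.

After a conjugation, $\beta$ induces the same permutation as $\delta=\sigma_1\cdots\sigma_{p-1}$. Then $\beta^{-1}\delta$ is a word in the standard generators $A_{ik}$ of the pure braid group and their inverses. The central element $\Delta^2$ is a product containing each $A_{ik}$ once. Rotating this product cyclically shows that $A_{ik}^{-1}\Delta^2$ is a product of the remaining generators. For a large integer $M$ and $q=Mp+1$, it follows that
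$$
\beta^{-1}\delta^q=\beta^{-1}\delta\Delta^{2M}
$$
is a product of generators $A_{ik}$ without inverses. The number of factors is
$$
\tfrac12\big((p-1)q-e(\beta)\big)=\tfrac12\big((p-1)q-(2g-1+p)\big)=d-g.
$$
Each $A_{ik}$ is conjugate to $\sigma_1^2$, so multiplication by it is achieved by changing one negative crossing to a positive one. The closure of $\delta^q$ is represented by the strand $e^{2\pi iqt/p}$, $t\in\RR/p\ZZ$, and this gives an orbit $T$ of $\lambda_{p,q}$.

We thus obtain a smooth family of positively transverse immersions $c_s:S^1\to S^3$, $s\in\RR$, which is a fixed parametrization of $K$ for $s\le0$ and of $T$ for $s\ge1$. It consists of embeddings except for $\nu$ generic crossing changes, each from negative to positive. Consider the immersion $(s,u)\mapsto(\Lambda s,c_s(u))$. The symplectic form pulls back to
$$
e^{\Lambda s}\big(\Lambda\,\lambda_0(\p_uc)+d\lambda_0(\p_sc,\p_uc)\big)\,ds\wedge du,
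$$
which is positive for large $\Lambda$. The double points of this immersion are the crossing changes. They are transverse, and they are positive because the local linking number of the two strands increases with $a$.

By \cite[Lemma~2.3]{Gompf}, a deformation through symplectic surfaces near each double point makes the two branches symplectically orthogonal. Choose a Darboux chart in which their tangent planes are the coordinate axes. A further $C^1$--small deformation makes each branch coincide with its tangent plane near the origin.
\end{proof}

We also need an estimate for the ellipsoid. Let $0=s_0<s_1<s_2<\ldots$ be the elements of the semigroup generated by $p$ and $q$.

\begin{lemma}
\label{lemma:semigroup}
We have $c_{\nu+1}(\lambda_{p,q})=s_{\nu+1}\le2d<pq-1$ and
$$
s_{\nu+1}-2\nu\le\max\{2,g\}.
$$
\end{lemma}

\begin{proof}
By Sylvester's formulas, the semigroup omits exactly $d$ positive integers, the largest being $2d-1$. Hence $s_d=2d=pq-p-q+1$ and $s_{d-1}\le2d-2$. Integers below $pq$ have at most one representation $ip+jq$ with $i,j\ge0$, and $\nu+1\le d$, so the first claim follows from (E3).

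If $g=1$, then $s_{\nu+1}-2\nu=2d-2(d-1)=2$. If $g\ge2$, then
$$
s_{\nu+1}\le s_{d-1}-(g-2)\le2d-g=2\nu+g.\qedhere
$$
\end{proof}

\subsection{The cobordism}

Choose a nondegenerate perturbation $\lambda_+$ of $\lambda_{p,q}$ that retains the orbits $P_1$, $P_2$ and $T$ with their periods. The orbits of $\lambda_{p,q}$ of period less than $pq$ are covers of the axes, and are nondegenerate. If the perturbation is small enough, we therefore have:
\begin{itemize}
\item every orbit of $\lambda_+$ of period at most $pq-\frac12$ covers $P_1$ or $P_2$;
\item $c_{\nu+1}(\lambda_+)<s_{\nu+1}+\frac12$.
\end{itemize}

Translate $Z_0$ upward so that it coincides with $\RR\times K$ on a region $\{a\le a_0\}$ whose interior contains the graphs of all the $\lambda_j$. Then choose $C>0$ so large that $Z_0$ coincides with $\RR\times T$ near and above the graph $Y_+$ of $C\lambda_+$. Set
$$
L=C\big(s_{\nu+1}+\tfrac12\big).
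$$
This constant does not depend on $j$.

In the Darboux chart at each double point, take a small copy $E_i$ of an ellipsoid $E(\epsilon,\epsilon')$, for $i=1,\ldots,\nu$. We choose $\epsilon/\epsilon'=1-\eta$ irrational, with $0<\eta<1/(\nu+1)$. Let $W_j$ be the region between the graph $Y_j$ of $\lambda_j$ and $Y_+$, with the interiors of the $E_i$ removed. After adding an exact form supported in the charts, we may assume that the Liouville form is the standard radial one near each $E_i$. Then $W_j$ is a connected exact cobordism with positive boundary $Y_+$ and negative boundary
$$
Y_-=Y_j\sqcup\p E_1\sqcup\ldots\sqcup\p E_\nu,
$$
and all the contact forms on its boundary are nondegenerate.

The surface $Z_0\cap W_j$ is embedded, connected and symplectic. Near $\p W_j$ it is tangent to the Liouville vector field, and its boundary consists of Reeb orbits: $T$, $K$, and the two axes of each $\p E_i$. It therefore extends by trivial half-cylinders to a surface $Z\subset\widehat W_j$. Choose generic admissible almost complex structures on the ends. These preserve $TZ$, so they extend to a compatible $J$ on $\widehat W_j$ for which $Z$ is holomorphic.

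\begin{prop}
\label{prop:nondegenerate}
For all large $j$, the form $\lambda_j$ has a simple orbit $\gamma_j$ of period less than $L$ with
$$
\muCZ(\gamma_j)=3,\qquad\slk(\gamma_j)=-1,\qquad\lk(\gamma_j,K)\le\max\{2,g\}.
$$
\end{prop}

\begin{proof}
Since $c_{\nu+1}(C\lambda_+)<L$, there is a cycle $x$ with $U^{\nu+1}[x]=[\emptyset]$ in $\ECH^L(Y_+)$. Let $U_0,U_1,\ldots,U_\nu$ be the $U$--maps of $Y_j,\p E_1,\ldots,\p E_\nu$. By (E4),
$$
U_0U_1\cdots U_\nu\widehat\Phi x=\emptyset+\p y
$$
for some chain $y$ of action less than $L$. The coefficient of $\emptyset$ in $\p y$ is zero, by Lemma~\ref{lemma:plane}(i) and because the differential of an irrational ellipsoid vanishes. The coefficient of $\emptyset$ on the left is therefore nonzero.

It follows that there are a generator $\alpha_+$ appearing in $x$ and a generator $\alpha_-=(\alpha_0,\alpha_1,\ldots,\alpha_\nu)$ of $Y_-$ such that
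$$
\langle\widehat\Phi\alpha_+,\alpha_-\rangle\ne0\qquad\text{and}\qquad\langle U_i\alpha_i,\emptyset\rangle\ne0\quad\text{for all $i$.}
$$
By Lemma~\ref{lemma:plane}(ii), $\alpha_0$ is a simple orbit $\gamma_j$ of index $3$ and self-linking number $-1$. In particular $\gamma_j\ne K$. The orbit sets $\alpha_1,\ldots,\alpha_\nu$ are nonempty.

By (E5) there is a broken $J$--holomorphic curve from $\alpha_+$ to $\alpha_-$. No component of it covers $Z$, since such a component would have a positive end at a cover of $T$, and $T$ has period $Cpq>L$. Lemma~\ref{lemma:filtration} thus gives $\fF(\alpha_-)\le\fF(\alpha_+)$.

The orbit set $\alpha_+$ consists of the axes, with multiplicities $m_1,m_2\ge0$ satisfying $C(m_1p+m_2q)<L$. By \eqref{eqn:axes},
$$
\fF(\alpha_+)=m_1p+m_2q\le s_{\nu+1}.
$$
The only simple orbits on $\p E_i$ are its two axes. They link each other once, and their rotation numbers in the Seifert framing are $\epsilon/\epsilon'$ and $\epsilon'/\epsilon$. Hence $\fF(\alpha_i)\ge2-\eta$ for $i\ge1$. Altogether,
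$$
\lk(\gamma_j,K)\le s_{\nu+1}-2\nu+\nu\eta.
$$
The left side is an integer and $\nu\eta<1$, so the result follows from Lemma~\ref{lemma:semigroup}.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem~\ref{thm:linking}]
The periods of the $\gamma_j$ are bounded, so a subsequence converges in $C^\infty$ to the $m$--fold cover of a simple orbit $\gamma$ of $\lambda$. Since $\muCZ(\gamma_j)=3$, we have $\rho(\gamma_j)<2$, and hence $m\rho(\gamma)\le2$. Dynamical convexity forces $m=1$. Thus $\gamma_j$ is transversely isotopic to $\gamma$ for large $j$, and $\slk(\gamma)=-1$. By Theorem~\ref{thm:HS}, $\gamma$ is unknotted. It is therefore a Hopf orbit distinct from $K$, and $\lk(\gamma,K)=\lk(\gamma_j,K)\le\max\{2,g\}$ for large $j$.
\end{proof}

\section{Positive braids}
\label{sec:braids}

\subsection{Coordinates on the complement of a Hopf orbit}
\label{subsec:frames}

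Let $\gamma$ be a Hopf orbit of a dynamically convex form with Reeb vector field $X$, and write $S^1=\RR/\ZZ$. Theorem~\ref{thm:HS} provides a fibration $t:S^3\setminus\gamma\to S^1$ by disks. Near $\gamma$, it is the angular coordinate of positively oriented tubular coordinates $(s,re^{2\pi it})$, where $s$ increases along the flow on $\gamma$. Let $M$ be the compact solid torus obtained by replacing $\gamma$ with the torus $\{r=0\}$. Then $X$ extends to a smooth vector field on $M$ tangent to $\p M$. That the pages are $\p$--strong global surfaces of section means that $dt(X)>0$ on all of $M$.

Identify $M$ with $\DD\times S^1$, where $\DD\subset\CC$ is the closed unit disk, so that $t$ is the second coordinate and $s$ is the angular coordinate on $\p\DD$. This identification preserves orientation, and the circles $\{z\}\times S^1$ with $z\in\p\DD$ are meridians of $\gamma$. A simple orbit $K\ne\gamma$ becomes a closed braid with $n=\lk(K,\gamma)$ strands. If $\beta\in B_n$ represents it, then $K\subset S^3$ is the usual closure of $\beta$.

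Projection along $X$ identifies $\xi$ with $T\DD$ over the interior of $M$, preserving orientations and the linearized flows.

\begin{lemma}
\label{lemma:frames}
Over the interior of $M$, the global frame of $\xi$ is homotopic to the constant frame of the rotating coordinate $z'=e^{2\pi it}z$. Consequently $\slk(K)=e(\beta)-n$.
\end{lemma}

\begin{proof}
It suffices to compare the frames along a small meridian of $\gamma$, since this generates $\pi_1(M)$. The vector $\p_r$ is tangent to the pages, and does not wind along this loop with respect to the constant frame of the coordinate $z$. It thus winds once positively with respect to the constant frame of $z'$. It also winds once positively with respect to any frame that extends over the meridian disk, such as the global one. This proves the first claim.

The push-off of $K$ in a constant $z$--direction has linking number $e(\beta)$ with $K$. A constant $z'$--direction makes $n$ negative turns relative to it.
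\end{proof}

\subsection{Flows on the disk with positive rotation}
\label{subsec:twist}

Let $V_t$, $t\in S^1$, be a smooth time-periodic vector field on a planar domain. Write $\widehat V=\p_t+V_t$ for its suspension and $\varphi^s$ for the flow of $\widehat V$. The argument $\theta$ of a solution of the linearized equation obeys
$$
\dot\theta=\Omega(x,\theta):=\big\langle DV_t(z)e^{i\theta},\,ie^{i\theta}\big\rangle,\qquad x=(z,t).
$$
This defines a lift of $\varphi^s$ to pairs $(x,\theta)$ with $\theta\in\RR/2\pi\ZZ$, which we call the \emph{angular flow}.

\begin{prop}
\label{prop:twist}
Suppose $V_t$ is defined on $\DD$, and is a nonzero counterclockwise tangent vector at each point of $\p\DD$. Assume $\int\Omega\,d\mu>0$ for every ergodic invariant probability measure $\mu$ of the angular flow that is carried by the interior of $\DD$. Then every periodic orbit of $\widehat V$ is isotopic, through closed braids in $\CC\times S^1$, to a positive closed braid.
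\end{prop}

\begin{proof}
\textit{Step~1: extension to the plane.} In polar coordinates $(r,\vartheta)$ on $\CC$, write $V_t=u\,\p_r+w\,\p_\vartheta$ near $\p\DD$, so $u=0$ and $w>0$ at $r=1$. Extend $u$ and $w$ smoothly to $r\ge1$, so that $w\ge w_0>0$ there and $w$ equals a constant $w_\infty$ for $r\ge2$. On $\{r\ge1\}$, multiply $u$ by $\chi((r-1)/\epsilon)$, where $\chi$ equals $1$ near $0$ and vanishes on $[1,\infty)$.

The annulus $\{1\le r\le2\}$ is invariant. On it, the first derivatives of $u$ and $w$ are bounded independently of $\epsilon$, and $\p_\vartheta u=O(\epsilon)$. Let $\phi$ be the angle between a solution $(\delta r,\delta\vartheta)$ of the linearized equation and the $\vartheta$--axis. Then
$$
|\dot\phi|\le C_0\big(\epsilon+|\sin\phi|\big),
$$
with $C_0$ independent of $\epsilon$. The time needed for $\phi$ to change by $\pi$ therefore tends to infinity as $\epsilon\to0$. The Euclidean argument of the solution differs from $\vartheta+\phi$ by a bounded amount, and $\dot\vartheta\ge w_0$. For small $\epsilon$, it follows that $\Omega$ has positive integral for every ergodic measure over the closed annulus.

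The same then holds for all invariant probability measures over the compact set $\{r\le2\}$. Consequently there is a time $\tau>0$ during which every argument increases by at least $2$. Indeed, otherwise a limit of averages along longer and longer trajectories would be an invariant measure with $\int\Omega\,d\mu\le0$. The conclusion extends to $\{r\ge2\}$, where $\Omega\equiv w_\infty$.

\smallskip
\textit{Step~2: a direction field that is crossed counterclockwise.} We claim that there is a smooth function $h:\CC\times S^1\to\RR$, vanishing for $r\ge3$, such that
\begin{equation}
\label{eqn:subsolution}
\widehat Vh(x)<\Omega(x,h(x))\qquad\text{for all $x$.}
\end{equation}
Let $\Psi_s(x,\theta)\in\RR$ be the solution of $\dot\theta=\Omega(\varphi^s(x),\theta)-\kappa$ with initial value $\theta$. Choose $\kappa\in(0,w_\infty)$ so small that $\Psi_\tau(x,\theta)\ge\theta+1$ for all $x$ and $\theta$, and set
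$$
h_0(x)=\inf_{s\ge0}\Psi_s\big(\varphi^{-s}(x),0\big).
$$
The expression on the right tends to infinity with $s$, uniformly in $x$. So the infimum may be taken over a fixed compact interval, and $h_0$ is continuous. It vanishes for $r\ge2$. Since $\Psi_s$ is increasing in $\theta$, we have $h_0(\varphi^s(x))\le\Psi_s(x,h_0(x))$ for $s\ge0$. The upper right Dini derivative of $h_0$ along the flow is thus bounded above by the continuous function
$$
G(x)=\Omega(x,h_0(x))-\kappa.
$$
Hence $\widehat Vh_0\le G$ in the sense of distributions.

Cover $\{r\le2\}$ by finitely many flow boxes contained in $\{r<3\}$. Choose a partition of unity $\{\chi_i\}$ subordinate to these boxes and the set $\{r>2\}$. Given $\kappa'>0$, convolution in each flow box gives a smooth function $h_i$ with $|h_i-h_0|<\kappa'$ and $\widehat Vh_i\le G+\kappa'$ on the support of $\chi_i$. On $\{r>2\}$ we take $h_i=0$. Then $h=\sum\chi_ih_i$ satisfies $|h-h_0|<\kappa'$ and
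$$
\widehat Vh=\sum\chi_i\widehat Vh_i+\sum(\widehat V\chi_i)(h_i-h_0)\le G+O(\kappa').
$$
For small $\kappa'$ this implies \eqref{eqn:subsolution}.

\smallskip
\textit{Step~3: straightening.} Consider the planar vector fields $N_t=e^{ih(\cdot,t)}$. They have no zeros, and they equal the constant vector $1$ outside the open square $(-3,3)^2$. By the Poincar\'e-Bendixson theorem, no trajectory of $N_t$ stays in the square for all positive or all negative time. Every trajectory therefore crosses the line $\{\operatorname{Re}z=-3\}$ exactly once.

Send $(y_1,y_2)$ to the point reached from $-3+iy_2$ by following $N_t$ for time $y_1+3$. This defines a smooth loop of orientation preserving diffeomorphisms of the plane. They equal the identity on a half-plane, so the loop is contractible, as $\operatorname{Diff}^+(\RR^2)$ retracts onto $\operatorname{GL}^+(2,\RR)$ by taking the derivative at a point. Passing to the coordinates $(y_1,y_2,t)$ thus does not change the isotopy class of any closed braid.

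In these coordinates $N_t=\p_{y_1}$, and $\widehat V=\p_t+F_1\p_{y_1}+F_2\p_{y_2}$ for some functions $F_1,F_2$. The inequality \eqref{eqn:subsolution} says that solutions of the linearized equation cross the direction of $N_t$ counterclockwise with nonzero speed. This property does not depend on the coordinates, and it now reads
$$
\p F_2/\p y_1>0.
$$
Suppose two strands of a periodic orbit have the same coordinate $y_2$ at some time. Then the strand with larger $y_1$ has strictly larger $\dot y_2$, so their difference crosses the $y_1$--axis counterclockwise. All crossings in the projection to the $(t,y_2)$--cylinder are therefore transverse and positive. A $C^1$--small perturbation that separates multiple crossings preserves this property, and exhibits a positive braid word.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
Write $X/dt(X)=\p_t+V_t$ in the coordinates $(z',t)$ of Lemma~\ref{lemma:frames}. Along $\p\DD$ the field $V_t$ is nonzero and points counterclockwise, because both $s$ and $t$ increase along the flow on $\p M$.

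Let $\mu$ be an ergodic measure of the angular flow carried by the interior. Choose a recurrent point whose time average of $\Omega$ equals $\int\Omega\,d\mu$, and times $t_k\to\infty$ at which its trajectory returns to a fixed compact subset of the interior. By Lemma~\ref{lemma:frames}, the changes of argument up to these times in the $z'$--frame and in the global frame differ by a bounded amount. The Reeb time elapsed is at least $t_k/\max_M dt(X)$. Hence \eqref{eqn:rotation} gives $\int\Omega\,d\mu\ge a/\max_M dt(X)>0$.

Proposition~\ref{prop:twist} therefore applies. In the coordinate $z'$ the orbit $K$ is represented by $\beta\Delta^2$, so this braid is conjugate to a positive word $\beta_+$. By Lemma~\ref{lemma:frames} and Theorem~\ref{thm:HS}, its length is
$$
e(\beta)+n(n-1)=(2g-1+n)+n(n-1)=n^2+2g-1.
$$

Finally, take $n$ Legendrian push-offs of the Legendrian unknot with Thurston-Bennequin number $-1$. They form the closure of $\Delta^{-2}$ and have total Thurston-Bennequin number $-n^2$. Inserting $\beta_+$ into the front adds one for each letter, and produces a Legendrian representative of $K$ with Thurston-Bennequin number $2g-1$. This is the $(-1)$--closure of $\beta_+$ in the terminology of \cite{CasalsNg}.
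\end{proof}

\subsection{Small genus and finiteness}

We recall some facts about the reduced Burau representation $\mathbf{B}$ of $B_3$, whose matrices have size two and entries in $\ZZ[x^{\pm1}]$; see \cite{KasselTuraev}. It is normalized by $\det\mathbf{B}(\sigma_i)=-x$. At $x=1$ it is the standard representation of the symmetric group. At $x=-1$ it induces the isomorphism $B_3/\langle\Delta^2\rangle\cong\operatorname{PSL}(2,\ZZ)$. The polynomial $\det(I-\mathbf{B}(\beta))$ is divisible by $1+x+x^2$. By unitarity \cite{Squier}, replacing $x$ with $x^{-1}$ turns $\tr\mathbf{B}(\beta)$ into $\tr\mathbf{B}(\beta^{-1})$.

We also use the twisted Lefschetz formula of Fried and Matsuoka \cite{Fried,Matsuoka}. Suppose a time-periodic flow on $\DD$ has a periodic orbit of minimal period $3$ with braid $\beta$. If $x^k$ has nonzero coefficient in $\tr\mathbf{B}(\beta)$, then there is an orbit of period $1$ whose total winding number around the three strands is $k$.

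\begin{proof}[Proof of Corollary~\ref{cor:lowGenus}]
Each $T(p,q)$ occurs on $\p E(p,q)$. Conversely, let $K$ be an orbit of genus $g\in\{1,2,3\}$, and choose a Hopf orbit $\gamma$ that minimizes $n=\lk(K,\gamma)$. Then $2\le n\le\max\{2,g\}$ by Theorem~\ref{thm:linking}, and the braid $\beta$ of $K$ has $e(\beta)=2g-1+n$. If $n=2$, then $\beta=\sigma_1^{2g+1}$ and $K=T(2,2g+1)$.

There remains the case $g=n=3$, in which $e(\beta)=8$. Consider the return map of the disk, in the coordinate $z$. An interior fixed point gives a closed braid with one strand, hence a Hopf orbit, and this links $K$ at least three times by the choice of $\gamma$. A fixed point on $\p\DD$ travels around $\p\DD$ a positive number of times, so its total winding number is also at least $3$. Thus all exponents in $Q(x)=-\tr\mathbf{B}(\beta)$ are at least $3$.

Since $\det\mathbf{B}(\beta)=x^8$, unitarity gives $Q(x)=x^8Q(x^{-1})$. Hence
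$$
Q(x)=b_1x^3+b_2x^4+b_1x^5
$$
for some integers $b_1,b_2$. The permutation of $\beta$ is a $3$--cycle, so $2b_1+b_2=Q(1)=1$. The polynomial $\det(I-\mathbf{B}(\beta))=1+Q(x)+x^8$ vanishes at a primitive cube root of unity, which gives $b_2=1+b_1$. Therefore $Q(x)=x^4$.

At $x=-1$ the trace is $-1$, so the image of $\beta$ in $\operatorname{PSL}(2,\ZZ)\cong\ZZ/2*\ZZ/3$ has order $3$. It is thus conjugate to the image of $(\sigma_1\sigma_2)^{\pm1}$. Since $\Delta^2=(\sigma_1\sigma_2)^3$, the braid $\beta$ is conjugate to a power of $\sigma_1\sigma_2$. Comparing exponent sums, this power is the fourth, and $K=T(3,4)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A strictly convex hypersurface gives a dynamically convex form with positive rotation. Ellipsoids are strictly convex, so the lists for $g\le3$ follow from Corollary~\ref{cor:lowGenus}. Let $K$ be a closed characteristic of genus $g\ge2$. By Theorems~\ref{thm:linking} and~\ref{thm:positive}, it is the closure of $\beta_+\Delta^{-2}$, where $\beta_+$ is a word of length $n^2+2g-1$ on $n\le g$ strands. This diagram has
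$$
(n^2+2g-1)+n(n-1)\le2g^2+g-1
$$
crossings, and only finitely many knots have such a diagram.
\end{proof}

\end{document}
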